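\documentclass[11pt,a4paper]{amsart}
\usepackage{amssymb}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{question}[theorem]{Question}
\numberwithin{equation}{section}
\def\RR{\mathbb R}
\def\ZZ{\mathbb Z}
\def\TT{\mathbb T}
\newcommand{\veps}{\varepsilon}

\title[Khinchin's conjecture for interval exchanges]{Khinchin's conjecture and Birkhoff sums of rough functions over interval exchanges}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Khinchin's conjecture on strong uniform distribution was disproved by Marstrand for rotations. We show that it holds for interval exchanges with any other irreducible permutation: given a starting point and a measurable set, almost every interval exchange visits the set with the expected frequency, with a power saving. We also extend the deviation theorem of Zorich to all square integrable functions, with an error term of optimal exponent $1/2$.
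\end{abstract}

\maketitle

\section{Introduction}

Let $d\geq2$ and let $\pi$ be a permutation of $\{1,\dots,d\}$ which is irreducible, that is, preserves no set $\{1,\dots,a\}$ with $1\le a<d$. Let $\Delta$ be the simplex of positive vectors $\lambda\in\RR^d$ with sum $1$, with its normalized Lebesgue measure. Put $\beta_a=\lambda_1+\dots+\lambda_a$ and $I_a=[\beta_{a-1},\beta_a)$. The interval exchange $T=T_\lambda$ is the bijection of $[0,1)$ given by
$$Tx=x+(\Omega\lambda)_a\quad(x\in I_a),\qquad (\Omega\lambda)_a=\sum_{\pi(b)<\pi(a)}\lambda_b-\sum_{b<a}\lambda_b .$$
We identify $[0,1)$ with $\TT=\RR/\ZZ$. If $\pi(a)-a$ is constant modulo $d$, then $T$ is a rotation of $\TT$, and we call $\pi$ a rotation too. For a real Borel function $f$, set $S_nf(x)=\sum_{k=0}^{n-1}f(T^kx)$. We ask how these sums grow when $f$ is fixed, has no regularity, and $\lambda$ is chosen at random.

The order of these choices matters, since by Krengel \cite{Kr} there is no rate in the ergodic theorem if the transformation is chosen first. Bayart, Buczolich and Heurteaux \cite[Theorem 1.2]{BBH} showed that for rotations there is one if the function comes first. For $f\in L^2$ with zero mean, $\sum_{k<n}f(x+k\alpha)=O(n^{1/2+\veps})$ for almost every $(x,\alpha)$, and $1/2$ is optimal for generic continuous functions. They then asked what happens when $x$ is prescribed \cite[Question 6.1]{BBH}.

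The problem with a prescribed point goes back to Khinchin \cite{Kh}. He conjectured in 1923 that, given a measurable set $B\subset\TT$, the sequence $(k\alpha)$ visits $B$ with frequency $|B|$ for almost every $\alpha$. Marstrand \cite{Mars} disproved this: there are sets $B$ of arbitrarily small measure such that
\begin{equation}\label{eq:marstrand}
\limsup_n\frac1n\sum_{k<n}\mathbf 1_B(k\alpha)=1\quad\text{for almost every }\alpha.
\end{equation}
Positive results are known along special subsequences (see \cite{CN,BS}) and, by a theorem of Beck \cite{Be}, for linear flows on tori. We prove that, among interval exchanges, rotations are the only exception.

To state the rate, let $\Gamma_\lambda\simeq\RR^d$ be the space of functions which are constant on each $I_a$. Zorich \cite{Z2} proved that, for almost every $\lambda$, every $\chi\in\Gamma_\lambda$ and every $\veps>0$,
\begin{equation}\label{eq:zorich}
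\sup_x\Big|S_n\chi(x)-n\int\chi\Big|=O(n^{\theta+\veps}).
\end{equation}
Here $\theta=\theta(\pi)$ is $0$ in genus one, and is the second normalized Kontsevich--Zorich exponent in higher genus. One always has $\theta<1$ \cite{Ve}.

\begin{theorem}\label{thm:khinchin}
Suppose that $\pi$ is not a rotation. Let $x\in[0,1)$, $p>1$ and $f\in L^p(\TT)$. Then $\frac1nS_nf(x)\to\int f$ for almost every $\lambda$. If $f\in L^2(\TT)$, then for almost every $\lambda$ and every $\veps>0$,
$$S_nf(x)=n\int f+O\big(n^{\frac{3+\theta}4+\veps}\big).$$
\end{theorem}

If $\pi$ is a rotation, \eqref{eq:marstrand} shows that the conclusion fails almost everywhere for $f=\mathbf 1_{x+B}$. Thus Khinchin's conjecture holds exactly for the permutations whose typical interval exchange is weakly mixing \cite{AF}.

Theorem \ref{thm:khinchin} will follow from a finer description of the sums. For regular functions, the theory of deviations reduces $S_nf$ to the Birkhoff sums of an element of $\Gamma_\lambda$, which are governed by the Kontsevich--Zorich cocycle. See Forni \cite{Fo} for flows and Sobolev functions, and \cite{MMY,Bu,MY} for interval exchanges and functions with roughly one derivative. We show that this reduction needs no regularity once the exceptional set of parameters may depend on $f$.

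For $0\leq s\leq 1/2$, let $\mathcal B^s$ be the space of functions such that $\sum_{|m|\geq L}|\hat f(m)|^2=O(L^{-2s})$. Then $\mathcal B^0=L^2(\TT)$, and $\mathcal B^s$ contains $H^s(\TT)$ and the H\"older space $\mathcal C^s(\TT)$. Set $\tau=0$ if $\ker\Omega$ contains a vector whose coordinates have nonzero sum, and $\tau=\theta$ otherwise.

\begin{theorem}\label{thm:deviation}
Let $\pi$ be irreducible, $0\leq s\leq1/2$ and $f\in\mathcal B^s$. For almost every $\lambda$ there is $\chi=\chi_\lambda\in\Gamma_\lambda$, with $\int\chi=\int f$, such that the following hold for every $\veps>0$.
\begin{enumerate}
\item[(i)] For almost every $(x,\lambda)$, $S_nf(x)=S_n\chi(x)+O(n^{1/2-s+\veps})$.
\item[(ii)] If $s>0$ and $f\in\mathcal C^s(\TT)$, then for almost every $\lambda$,
$$\sup_x|S_nf(x)-S_n\chi(x)|=O(n^{1-2s+\veps}).$$
\item[(iii)] If $\pi$ is not a rotation, then for every $x$ and almost every $\lambda$,
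$$S_nf(x)=S_n\chi(x)+O\big(n^{\frac{3+\tau}4+\veps}\big).$$
\end{enumerate}
\end{theorem}

In particular, every $f\in L^2$ with zero mean satisfies $S_nf(x)=O(n^{\max(1/2,\theta)+\veps})$ for almost every $(x,\lambda)$. For $d=2$ this is the upper bound of \cite{BBH} on the circle. By (ii), the estimate \eqref{eq:zorich} holds almost surely for any given $\frac12$-H\"older function. For the permutation reversing an odd number $d$ of intervals, $(1,-1,\dots,1)\in\ker\Omega$, so $\tau=0$, while $\theta\to1$ as $d\to\infty$ \cite{EKMZ}. For large odd $d$, (iii) therefore gives Zorich's exponent $\theta$ for any measurable set and any prescribed point.

We do not claim that the exponents in (ii) and (iii) are optimal. The one in (i) is.

\begin{theorem}\label{thm:sharp}
Let $0\leq s<1/2$. There is $f\in\mathcal C^s(\TT)$ such that, for almost every $(x,\lambda)$ and every $\chi\in\Gamma_\lambda$,
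$$\limsup_n\frac{\log|S_nf(x)-S_n\chi(x)|}{\log n}\geq\frac12-s.$$
For $s=0$, this holds for a residual set of continuous functions with zero mean.
\end{theorem}

In genus two $\theta\leq1/2$ \cite{Ba}, so the sums of a generic continuous function with zero mean have growth exponent exactly $1/2$, as they do for rotations.

The proof in \cite{BBH} rests on the exact orthogonality of the functions $f(x+k\alpha)$. This is lost for interval exchanges, since $T_\lambda^kx$ is an affine function of $(x,\lambda)$ only on very small cells. In Section \ref{sec:typical} we recover square-root cancellation for high frequencies by an induction on scales. In Section \ref{sec:prescribed} the starting point can no longer move, and its role is taken by a second direction in $\Delta$, which exists unless $\pi$ is a rotation.

\section{Preparatory lemmas}

Throughout, $N$ is a large power of $2$ and $\eta\in(0,1/10)$ is fixed but arbitrarily small. Constants may depend on $\pi$, $f$, $\eta$ and $\veps$. In almost sure statements they may also depend on $x$ and $\lambda$.

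For $n\geq1$ and $\kappa\in(0,1)$, let $D(n,\kappa)$ be the set of $\lambda$ such that, for each $1\leq m\leq n$, the points
$$0,\quad 1,\quad T^{-k}\beta_a\qquad(1\leq a<d,\ 0\leq k\leq m)$$
are at mutual distances at least $\kappa/m$. In particular $\min_a\lambda_a\geq\kappa$. It is known that
\begin{equation}\label{eq:dioph}
\text{for almost every $\lambda$,\quad $\lambda\in D(2N,N^{-\eta})$ for all large $N$.}
\end{equation}
Indeed, for almost every $\lambda$ there is no connection, and Marchese's theorem \cite[Theorem 1.3]{Mar} gives $|T^kv-\beta_a|\geq c_\veps(k+1)^{-1-\veps}$ for $k\geq0$, $1\le a<d$ and every endpoint $v\neq0,1$ of an interval $TI_b$. After at most $m$ iterations, each gap between the above points is bounded either by two of the points $\beta_0,\dots,\beta_d$, or by such a pair $T^kv,\beta_a$ with $k\leq m$. See also \cite{Ki}.

The next lemma is classical. We include the proof for the sake of the constants.

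\begin{lemma}\label{lem:return}
Let $\lambda\in D(n,\kappa)$, $1\leq k\leq n$, $1\le a<d$ and $y\in[0,1)$. Then
$$|T^ky-\beta_a|\geq\min\big(\kappa/k,\,|y-T^{-k}\beta_a|\big)\quad\text{and}\quad|T^ky-y|\geq\kappa/k.$$
\end{lemma}

\begin{proof}
For $0\leq i<k$, the point $T^{-i-1}\beta_a$ is at distance at least $\kappa/k$ from $\beta_0,\dots,\beta_d$. Hence $T^{-1}$ is a translation on the open interval of radius $\kappa/k$ about $T^{-i}\beta_a$. By iteration, so is $T^{-(k-i)}$. The case $i=0$ gives the first inequality.

For the second, let $y'$ be the largest point not exceeding $y$ among $0$ and the $T^{-i}\beta_b$, $0\le i<k$, $1\le b<d$. Then $T^ky-y=T^ky'-y'$. By irreducibility $0=T\beta_b$ for some $1\le b<d$, so in all cases $y'=T^{-i}\beta_b$ with $-1\leq i<k$. Note that $T^{-1}$ is a translation on $[0,\kappa)$. If $|T^ky'-y'|<\kappa/k$, applying $T^{-(k-i)}$ gives $|\beta_b-T^{-k}\beta_b|<\kappa/k$, a contradiction.
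\end{proof}

We now describe how orbits move with the parameter. Let $V=\{v\in\RR^d;\ \sum v_a=0\}$ and regard $\Omega v$ as an element of $\Gamma_\lambda$. The itinerary of $(x,\lambda)$ is the sequence of the intervals $I_a$ containing $x,Tx,\dots$ If $v\in V$ and the itineraries of $(x,\lambda)$ and $(x+t,\lambda+v)$ have the same first $k$ terms, then
\begin{equation}\label{eq:move}
T^k_{\lambda+v}(x+t)=T^k_\lambda x+t+S_k(\Omega v)(x),
\end{equation}
where the last sum depends only on these $k$ terms. The points $\beta_a$ move by at most $\|v\|_1$. By induction on $k$, the itinerary is preserved as long as these two displacements add up to less than the distance from $T^kx$ to the $\beta_a$.

Let $u\in V$ be given by $u_a=a-\pi(a)$. Up to sign, this is the usual suspension datum. By irreducibility, $\sum_{\pi(b)<\pi(a)}u_b\geq0$ with equality only if $\pi(a)=1$, and $\sum_{b<a}u_b\leq0$ with equality only if $a=1$. So $h=\Omega u$ has positive integer entries. Let $H$ be the largest one and set
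$$a_k=S_kh(x),\qquad\text{so that}\quad |j-k|\leq|a_j-a_k|\leq H|j-k|.$$
We also set $c=1/(30(1+\|u\|_1))$.

Fix a smooth $w\geq0$ on $\RR^2$, supported in $[-2,2]^2$, with $w\geq1$ on $[-1,1]^2$. Let $F$ be a semialgebraic subset of a Euclidean space, let $\Phi$ be a linear map from $\RR^2$ to that space, and put $F'=F+\Phi([-1,1]^2)$. Since $F\subset F'+\Phi z$ for $z\in[-1,1]^2$, every Borel function $\Psi\geq0$ satisfies
\begin{equation}\label{eq:average}
\int_F\Psi\leq\int_{F'}\int_{\RR^2}w(z)\Psi(\xi+\Phi z)\,dz\,d\xi.
\end{equation}
The inner integrals will be estimated as follows.

\begin{lemma}\label{lem:decor}
Let $g\in L^2(\TT)$ be real, with $\hat g(m)=0$ for $|m|<L$. Let $0<\delta\leq1$ and let $v,v'\in\RR^2$ have norm at least $\delta$. For all $y,y'\in\RR$ and $r\geq0$,
$$\Big|\int w(z)g(y+v\cdot z)g(y'+v'\cdot z)\,dz\Big|\leq\frac{C_r}{\delta}\Big(1+\frac{L|\det(v,v')|}{|v'|}\Big)^{-r}\|g\|_2^2.$$
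\end{lemma}

\begin{proof}
By density we may assume that $g$ is a trigonometric polynomial. Since $\hat w$ decays rapidly, the left side is at most
$$C_r\sum_{m,m'}|\hat g(m)||\hat g(m')|\,(1+|mv+m'v'|)^{-r-2}.$$
For $|m|\geq L$ we have $|mv+m'v'|\geq L|\det(v,v')|/|v'|$. The kernel $(1+|mv+m'v'|)^{-2}$ has row and column sums $O(1/\delta)$, and Schur's test concludes the proof.
\end{proof}

\section{Birkhoff sums of rough functions - I: typical points}\label{sec:typical}

In this section we prove parts (i) and (ii) of Theorem \ref{thm:deviation}. Put
$$M_\ell g(x)=\max_{0\leq i\leq j\leq\ell}\Big|\sum_{i\leq k<j}g(T^kx)\Big|.$$
The main step is the following maximal inequality.

\begin{lemma}\label{lem:key}
If $g\in L^2(\TT)$ and $\hat g(m)=0$ for $|m|<N$, then
$$\int_{D(N,N^{-\eta})}\int_0^1(M_Ng)^2\,dx\,d\lambda\leq CN^{1+5\eta}\|g\|_2^2,$$
where $C$ depends only on $\pi$ and $\eta$.
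\end{lemma}

\begin{proof}
Assume $\|g\|_2=1$. Let $E(\ell,\kappa)$ be the set of $(x,\lambda)$ such that $\min_a\lambda_a\geq\kappa$ and $|T^jx-T^kx|\geq\kappa/|j-k|$ for $0\leq j<k<\ell$. Put
$$A(\ell,\kappa)=\int_{E(\ell,\kappa)}(M_\ell g)^2.$$
By Lemma \ref{lem:return} it suffices to bound $A(N,N^{-\eta})$. The map $(x,\lambda)\mapsto(T^ix,\lambda)$ preserves the measure, and it sends $E(\ell,\kappa)$ into $E(p,\kappa)$ when $0\le i\le \ell-p$.

Let $R$ be the power of $2$ in $(N^\eta/2,N^\eta]$. We claim that
\begin{equation}\label{eq:induction}
A(\ell,\kappa)\leq CR(\log N)^2\big(A(\ell',\kappa/2)+1\big)
\end{equation}
whenever $\ell=R\ell'\leq N^{1-3\eta}$ and $\kappa\geq2^{-2/\eta}N^{-\eta}$.

\smallskip
\noindent\textsc{First step: }\emph{cutting at the discontinuities.} Let $(x,\lambda)\in E(\ell,\kappa)$. Call a time $k<\ell$ singular if $T^kx$ is at distance less than $\kappa/\ell$ from one of $\beta_0,\dots,\beta_d$. There are at most $2d+2$ singular times. Divide $[0,\ell)$ into $R$ blocks of length $\ell'$. Call run an interval $[ip,(i+1)p)\subset[0,\ell)$ with $p\in\{\ell',2\ell',4\ell',\dots,\ell\}$. Every subinterval of $[0,\ell)$ is the disjoint union of at most $2d+4$ intervals lying in distinct blocks and of $O(\log N)$ runs without singular times. By the Cauchy--Schwarz inequality and invariance,
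\begin{equation}\label{eq:cut}
A(\ell,\kappa)\leq CRA(\ell',\kappa)+C\log N\sum_p\frac\ell p\int_{F_p}|S_pg|^2.
\end{equation}
Here $F_p$ is the set of points of $E(p,\kappa)$ whose first $p$ iterates, starting with $x$, stay at distance at least $\kappa/\ell$ from $\beta_0,\dots,\beta_d$.

\smallskip
\noindent\textsc{Second step: }\emph{orthogonality of the blocks.} Let $\rho=c\kappa/\ell$ and
$$\Phi z=\Big(\rho z_1,\ \frac{\rho z_2}{H\ell}\,u\Big).$$
Add $\Phi z$, with $z\in[-3,3]^2$, to a point of $F_p$. By \eqref{eq:move}, for $k<p$ the $k$-th iterate moves by $v_k\cdot z$, where
$$v_k=\rho\Big(1,\frac{a_k}{H\ell}\Big).$$
This displacement is at most $6\rho$, and the $\beta_a$ move by at most $3\rho\|u\|_1$. So the first $p$ terms of the itinerary are indeed unchanged. Distances between iterates change by at most $3\rho$, so the new point lies in $E(p,\kappa/2)$.

Apply \eqref{eq:average} to $F_p$ and $|S_pg|^2$. Write $S_pg=\sum_iX_i$, where the $X_i$ are the sums over the $p/\ell'$ blocks. The products $X_iX_{i'}$ with $|i-i'|\leq1$ add up to at most $3\sum X_i^2$. Since $F_p'+\Phi z\subset E(p,\kappa/2)$ on the support of $w$, they contribute at most $C(p/\ell')A(\ell',\kappa/2)$.

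The other products only involve times with $|j-k|\geq\ell'$. For these, $\rho\le|v_j|,|v_k|\le2\rho$ and
$$\frac{N|\det(v_j,v_k)|}{|v_k|}\geq\frac{N\rho}{2HR}\geq C^{-1}N^\eta.$$
By Lemma \ref{lem:decor} with $r$ large in terms of $\eta$, their total contribution is $O(1)$. Thus
$$\int_{F_p}|S_pg|^2\leq C\frac p{\ell'}\big(A(\ell',\kappa/2)+1\big),$$
and \eqref{eq:induction} follows from \eqref{eq:cut}.

\smallskip
Finally, let $\ell=R^i$ be the largest power of $R$ not exceeding $N^{1-3\eta}$. Then $i\leq2/\eta$ and $N/\ell\leq N^{4\eta}$. Since $A(1,\kappa)\leq1$, iterating \eqref{eq:induction} gives $A(\ell,N^{-\eta})\leq C\ell(\log N)^{4/\eta}$. Dividing $[0,N)$ into intervals of length $\ell$, we obtain
$$A(N,N^{-\eta})\leq(N/\ell)^2A(\ell,N^{-\eta})\leq CN^{1+5\eta}.\qedhere$$
\end{proof}

Now fix $f\in\mathcal B^s$ and put $\sigma=1/2-s$. Let $P_Jf$ be the part of the Fourier series of $f$ with $|m|<2^J$, and let $f_j=P_{j+1}f-P_jf$. For these trigonometric polynomials, the mean square bound yields a uniform one.

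\begin{lemma}\label{lem:uniform}
For almost every $\lambda$ and every $\veps>0$, there is $C$ such that, for all $j\geq0$, $n\geq1$ and $g\in\{f_j,2^{-j}f_j'\}$,
$$\sup_x|S_ng(x)|\leq C(1+n2^{-j})2^{j(\sigma+\veps)}.$$
\end{lemma}

\begin{proof}
Let $N=2^j$ and $\kappa=N^{-\eta}$. By subdivision we may assume $n\leq N$. Let $\lambda\in D(N,\kappa)$. Every $x$ lies in an interval $K$ of length $\kappa/(2N)$ on which $T,\dots,T^N$ are translations. Hence
$$|S_ng(x)|^2\leq\frac1{|K|}\int_K|S_ng|^2+2\int_K|S_ng||S_ng'|\leq\frac{3N}\kappa\int_K\big(|S_ng|^2+|S_n(g'/N)|^2\big).$$
By Lemma \ref{lem:return}, the sets $T^{-i}K$, $0\leq i<N$, are disjoint. For these $i$ we also have $|S_ng(y)|\leq(M_Ng+M_Ng\circ T^N)(T^{-i}y)$. Therefore
$$N\int_K|S_ng|^2\leq4\int_0^1(M_Ng)^2,$$
and likewise for $g'/N$. Both functions have $L^2$ norm $O(N^{-s})$, so Lemma \ref{lem:key} gives
$$\int_{D(N,\kappa)}\sup_x\max_{n\leq N}|S_ng(x)|^2\,d\lambda\leq CN^{2\sigma+6\eta}.$$
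The result follows from the Borel--Cantelli lemma and \eqref{eq:dioph}.
\end{proof}

To construct $\chi$ we use the Rauzy--Veech--Zorich induction. The facts recalled here can be found in \cite{Z1}, \cite[Sections 1, 2 and 4]{MMY} and \cite[Section 3]{MY}. For almost every $\lambda$ there are nested intervals $I^{(k)}$, with $I^{(0)}=[0,1)$, on which the first return map exchanges $d$ intervals $I^{(k)}_a$. All points of $I_a^{(k)}$ have the same return time $q_{k,a}$ and the same itinerary until that time. We call such a piece of orbit a passage of level $k$ and type $a$. A passage of level $k+1$ and type $a$ consists of $(Z_k)_{ab}$ passages of level $k$ and type $b$, $1\le b\le d$, where $Z_k\in SL_d(\ZZ)$. With $B_k=Z_{k-1}\cdots Z_0$, the sum of $\chi\in\Gamma_\lambda$ over a passage of level $k$ and type $a$ is $(B_k\chi)_a$. Moreover, there is $\Theta>0$ such that, with $Q_k=e^{\Theta k}$:
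\begin{itemize}
\item $|I^{(k)}|=Q_k^{-1+o(1)}$, $q_{k,a}=Q_k^{1+o(1)}$ and $\|Z_k\|=Q_k^{o(1)}$;
\item by Oseledets' theorem, there is a basis $(e_i)$ of $\RR^d$ such that $\|B_ke_i\|=Q_k^{\theta_i+o(1)}$, where $\sum\theta_i=0$;
\item every finite piece of orbit is a concatenation of passages, with $O(\|Z_k\|)$ passages of level $k$ for each $k$.
\end{itemize}
The following argument adapts the correction procedure of \cite{MMY,Bu}. Here the function is truncated at a frequency which depends on the level.

\begin{lemma}\label{lem:low}
For almost every $\lambda$ there is $\chi\in\Gamma_\lambda$, with $\int\chi=\int f$, such that for every $\veps>0$,
$$\sup_x|S_n(P_Jf-\chi)(x)|\leq C2^{J(\sigma+\veps)}\qquad\text{whenever }n\leq2^J.$$
\end{lemma}

\begin{proof}
Each estimate below holds for every $\veps>0$. Let $J_k$ be the least integer with $2^{J_k}\geq Q_k$. Define $\varphi_k\in\RR^d$ by letting $\varphi_{k,a}$ be the value of $S_{q_{k,a}}P_{J_k}f$ at the left endpoint of $I_a^{(k)}$. For $x\in I^{(k)}_a$, $q=q_{k,a}$ and $J\geq J_k$, Lemma \ref{lem:uniform} gives
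\begin{equation}\label{eq:passage}
|S_qP_Jf(x)-\varphi_{k,a}|\leq|I^{(k)}|\sum_{j<J_k}\|S_qf_j'\|_\infty+\sum_{J_k\leq j<J}\|S_qf_j\|_\infty\leq C2^{J(\sigma+\veps)}.
\end{equation}
Taking $J=J_{k+1}$ and decomposing a passage of level $k+1$, we get
$$\|\varphi_{k+1}-Z_k\varphi_k\|\leq CQ_k^{\sigma+\veps}.$$

Write $\varphi_k=\sum_it_{k,i}B_ke_i$. Since $\det B_k=1$ and $\sum\theta_i=0$, Cramer's rule shows that the $i$-th coordinate form of the basis $(B_ke_i)$ has norm at most $Q_k^{-\theta_i+o(1)}$. Hence $|t_{k+1,i}-t_{k,i}|\leq CQ_k^{\sigma-\theta_i+\veps}$. Put $t_i=\lim_kt_{k,i}$ if $\theta_i>\sigma$, and $t_i=0$ otherwise. In both cases $|t_{k,i}-t_i|\leq CQ_k^{\sigma-\theta_i+\veps}$. So $\chi=\sum t_ie_i$ satisfies
$$\|\varphi_k-B_k\chi\|\leq CQ_k^{\sigma+\veps}.$$
By \eqref{eq:passage}, the sum of $P_{J'}f-\chi$ over a passage of level $k$ is therefore $O(2^{J'(\sigma+\veps)})$ whenever $J'\geq J_k$.

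A piece of orbit of length $n\leq2^J$ consists of $O(n^\veps)$ passages, whose levels satisfy $Q_k\leq Cn^{1+\veps}$. Choose $J'\geq J$ at least equal to all the corresponding $J_k$, with $2^{J'}\leq C2^{J(1+\veps)}$. This gives the required bound for $S_n(P_{J'}f-\chi)$, and Lemma \ref{lem:uniform} gives it for $S_n(P_{J'}f-P_Jf)$. Finally, integrating in $x$ with $n=2^J\to\infty$ shows that $\int\chi=\int f$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:deviation}, parts (i) and (ii)]
Take $\chi$ from Lemma \ref{lem:low}. Let $N=2^J$. Since $\|f-P_Jf\|_2=O(N^{-s})$, Lemma \ref{lem:key}, \eqref{eq:dioph} and the Borel--Cantelli lemma show that, for almost every $(x,\lambda)$,
$$M_N(f-P_Jf)(x)\leq N^{\sigma+3\eta}\quad\text{for all large }N.$$
Together with Lemma \ref{lem:low} for $N/2<n\leq N$, this proves (i).

If $f\in\mathcal C^s(\TT)$, then $\|f-P_Jf\|_\infty=O(J2^{-Js})$. For $n^2\leq2^J<2n^2$ we get
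$$\sup_x|S_n(f-\chi)(x)|\leq C2^{J(1/2-s+\veps)}+CnJ2^{-Js}\leq Cn^{1-2s+2\veps}.\qedhere$$
\end{proof}

\section{Birkhoff sums of rough functions - II: prescribed points}\label{sec:prescribed}

In this section $x\in[0,1)$ is fixed and $\pi$ is not a rotation. Lemma \ref{lem:low} is uniform in $x$, and it saves a power of $n$ for frequencies up to $n^{2-\veps}$. It remains to treat the higher frequencies. We first check that the orbit of $x$ keeps away from the discontinuities.

\begin{lemma}\label{lem:avoid}
For almost every $\lambda$ and all large $N$,
\begin{equation}\label{eq:avoid}
|T^kx-\beta_a|\geq N^{-1-\eta}\qquad(0\leq k<2N,\ 1\leq a<d).
\end{equation}
\end{lemma}

\begin{proof}
Almost surely $T^kx\neq\beta_a$ for all $k\ge0$ and $1\le a<d$. For $x=0$ this is part of \eqref{eq:dioph}. For $0<x<1$, an equality means that some linear form in $\lambda$ with integer coefficients takes the value $x$, and no such form equals $x$ on all of $\Delta$.

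Let $\kappa=N^{-\eta/3}$. Let $W_N$ be the set of $\lambda\in D(2N,\kappa)$ such that $|x-T^{-k}\beta_a|<\kappa^2/N$ for some $a$ and some $k\in[N,2N)$. By Lemma \ref{lem:return}, \eqref{eq:dioph} and the Borel--Cantelli lemma, it suffices to prove that $|W_N|=O(\kappa)$.

Take $\lambda\in W_N$ and $|t|\leq t_0=c\kappa/(HN^2)$. By induction on $k<2N$, the $k$-th preimage of the $a$-th discontinuity of $T_{\lambda+tu}$ is
$$T^{-k}\beta_a+t\Big(u_1+\dots+u_a-\sum_{i=1}^kh(T^{-i}\beta_a)\Big).$$
Indeed, these points are $\kappa/(2N)$-separated at $t=0$, also from $0$ and $1$, and they move by at most $\kappa/(10N)$. For the same reason, at most one of them ever comes within $\kappa^2/N$ of $x$. If $k\geq N$, its speed is at least $N/2$. So $\lambda+tu\in W_N$ only for a set of $t\in[-t_0,t_0]$ of measure $O(\kappa t_0)$. Divide each line parallel to $u$ into segments of parameter length $t_0$ and apply Fubini's theorem to get $|W_N|=O(\kappa)$.
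\end{proof}

The assumption on $\pi$ enters only through the next lemma.

\begin{lemma}\label{lem:rank}
The space $\Omega V$ has dimension at least $2$.
\end{lemma}

\begin{proof}
The entry $\Omega_{ab}$ is $1$ if $a<b$ and $\pi(a)>\pi(b)$, it is $-1$ if $a>b$ and $\pi(a)<\pi(b)$, and it is $0$ otherwise. Suppose $\dim\Omega V\leq1$. By antisymmetry, the rows of $\Omega$ lie on an affine line. The first entry of row $a$ is $0$ if $a\in\mathcal A=\{a;\ \pi(a)\geq\pi(1)\}$ and is $-1$ otherwise. Both cases occur, so the first entry determines the row.

If $a$ and $b$ both belong to $\mathcal A$, or both to its complement, then $\Omega_{ab}=\Omega_{bb}=0$. Hence $\pi$ is increasing on these two sets. If $a\in\mathcal A$ and $b\notin\mathcal A$, then $\Omega_{ab}=\Omega_{1b}=1$, so $a<b$. Thus $\pi$ is a rotation, a contradiction.
\end{proof}

Put $Y=N^{(1+\tau)/2+3\eta}$. Call an itinerary of length $2N$ \emph{transverse} if there is $v\in V$, with $\|v\|_1\leq N^\eta$, such that the sums $b_k=S_k(\Omega v)(x)$ satisfy
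\begin{gather}
|b_k|\leq N^{\tau+\eta}\quad\text{for }0\le k<2N,\label{eq:trans1}\\
\#\{k\in[N,2N);\ |a_jb_k-a_kb_j|\leq Y\}\leq YN^{2\eta}\quad\text{for each }j\in[N,2N).\label{eq:trans2}
\end{gather}
This says that most pairs of iterates move independently when $\lambda$ varies in the directions $u$ and $v$.

\begin{lemma}\label{lem:transverse}
For almost every $\lambda$ and all large $N$, the itinerary of length $2N$ of $(x,\lambda)$ is transverse.
\end{lemma}

\begin{proof}
\textsc{First case: }there is $v_0\in\ker\Omega$ with sum $1$. Then $\tau=0$. Take $v=\lambda-v_0$, so that $b_k=T^kx-x$ and \eqref{eq:trans1} holds. The times counted in \eqref{eq:trans2} satisfy $|b_k-a_kb_j/a_j|\leq Y/N$, and $|b_j/a_j|\leq1/N$. Divide $[N,2N)$ into $O(N/Y)$ intervals of length at most $Y$. For the times counted in one of them, the points $T^kx$ lie in an interval of length $(H+2)Y/N$. By \eqref{eq:dioph} and Lemma \ref{lem:return}, they are $N^{-\eta}/Y$-separated. So the total number is $O(N/Y+YN^\eta)$, which gives \eqref{eq:trans2}.

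\smallskip
\noindent\textsc{Second case: }there is no such $v_0$. Then $\tau=\theta$. By Lemma \ref{lem:rank}, there is $u'\in V\cap\ZZ^d$ such that $h'=\Omega u'$ is not proportional to $h$. Put
$$\gamma=\frac{\sum_a\lambda_ah'_a}{\sum_a\lambda_ah_a},\qquad v=u'-\gamma u,\qquad a'_k=S_kh'(x)\in\ZZ.$$
The function $\Omega v$ has zero mean. By \eqref{eq:zorich}, $b_k=a_k'-\gamma a_k=O(N^{\theta+\eta/2})$ for $k<2N$, which gives \eqref{eq:trans1}. The distribution of $\gamma$ is absolutely continuous. So, almost surely, $|p-\gamma q|\geq C^{-1}q^{-1-\eta/2}$ for all integers $p$ and $q\geq1$.

Fix $j\in[N,2N)$ and write $(a_j,a'_j)=e\,(q,p)$, where $e$ is the greatest common divisor. Then $N/e\leq q\leq2HN/e$ and $e|p-\gamma q|=|b_j|$. Hence $e^2\leq CN^{1+\theta+\eta}$, and in particular $e\leq Y$. Now
$$a_jb_k-a_kb_j=e\,(qa'_k-pa_k)$$
takes at most $3Y/e$ values in $[-Y,Y]$. Each value determines $a_k$ modulo $q$. As the $a_k$ are distinct integers in $[1,2HN]$, each value is taken at most $2He+1$ times. The number in \eqref{eq:trans2} is therefore $O(Y)$.
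\end{proof}

Let $G_N$ be the set of $\lambda\in D(2N,N^{-\eta})$ which satisfy \eqref{eq:avoid} and give a transverse itinerary. We have shown that almost every $\lambda$ belongs to $G_N$ for all large $N$.

\begin{lemma}\label{lem:high}
There is $C=C(\pi,\eta)$ such that, for every $g\in L^2(\TT)$,
\begin{equation}\label{eq:diagonal}
\int_{G_N}\sum_{N\leq k<2N}|g(T^kx)|^2\,d\lambda\leq CN^{1+\eta}\|g\|_2^2.
\end{equation}
If moreover $\hat g(m)=0$ for $|m|<L=N^{(3+\tau)/2}$, then
\begin{equation}\label{eq:high}
\int_{G_N}\big(M_Ng(T^Nx)\big)^2\,d\lambda\leq CN^{(3+\tau)/2+7\eta}\|g\|_2^2.
\end{equation}
\end{lemma}

\begin{proof}
Assume $\|g\|_2=1$. Partition $G_N$ into sets $F$ according to the itinerary of length $2N$. For each $F$, fix a vector $v$ as in the definition of transversality. Put $\rho=cN^{-1-\eta}$ and
$$\Phi z=\frac{\rho z_1}{2HN}\,u+\frac{\rho z_2}{N^{\tau+\eta}}\,v,\qquad v_k=\rho\Big(\frac{a_k}{2HN},\frac{b_k}{N^{\tau+\eta}}\Big).$$
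Add $\Phi z$, with $z\in[-3,3]^2$, to a point of $F$. The result is still in $\Delta$. For $k<2N$, the $k$-th iterate of $x$ moves by $v_k\cdot z$, which is at most $6\rho$ in modulus, and the $\beta_a$ move by at most $3\rho(\|u\|_1+1)$. By \eqref{eq:avoid}, the itinerary is unchanged.

In particular, the sets $F'$ in \eqref{eq:average} are disjoint subsets of $\Delta$. It is thus enough to bound the inner integral in \eqref{eq:average} for a fixed $\lambda\in F'$. Put $g_k(z)=g(T^k_\lambda x+v_k\cdot z)$ for $N\leq k<2N$.

For these $k$ we have $\rho/(2H)\leq|v_k|\leq2\rho$. So the image of $w(z)\,dz$ under $z\mapsto T_\lambda^kx+v_k\cdot z$ has density $O(1/\rho)$. These images have disjoint supports in $[0,1)$. Indeed, they lie within $6\rho$ of the iterates of $x$ for one parameter in $F$, and those are $N^{-1-\eta}/2$-separated by Lemma \ref{lem:return}. Hence
\begin{equation}\label{eq:localdiag}
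\sum_{N\leq k<2N}\int w\,g_k^2\leq CN^{1+\eta},
\end{equation}
which proves \eqref{eq:diagonal}.

If $|a_jb_k-a_kb_j|>Y$, then
$$\frac{L|\det(v_j,v_k)|}{|v_k|}\geq\frac{L\rho Y}{4HN^{1+\tau+\eta}}=\frac{c}{4H}N^\eta,$$
so $\int wg_jg_k=O(N^{-4})$ by Lemma \ref{lem:decor}. For the other pairs we use $2|g_jg_k|\leq g_j^2+g_k^2$ and \eqref{eq:trans2}. For every interval $U\subset[N,2N)$, this gives
$$\int w\,\Big|\sum_{k\in U}g_k\Big|^2\leq YN^{2\eta}\sum_{k\in U}\int w\,g_k^2+CN^{-2}.$$
We finish as in the Menshov--Rademacher inequality. Every interval is a disjoint union of $O(\log N)$ dyadic intervals, and each $k$ lies in $O(\log N)$ dyadic subintervals of $[N,2N)$. By \eqref{eq:localdiag},
$$\int w\,\max_U\Big|\sum_{k\in U}g_k\Big|^2\leq C(\log N)^2\,YN^{1+3\eta}\leq CN^{(3+\tau)/2+7\eta}.\qedhere$$
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:deviation}, part (iii)]
Let $J$ be the least integer with $2^J\geq N^{(3+\tau)/2}$. By \eqref{eq:high} and the Borel--Cantelli lemma, for almost every $\lambda$ and all large $N$,
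$$M_N(f-P_Jf)(T^Nx)\leq N^{(3+\tau)/4+4\eta}.$$
Since $\sigma\leq1/2$, Lemma \ref{lem:low} gives the same bound for $M_N(P_Jf-\chi)(T^Nx)$. It remains to sum over the powers $N\leq n$ of $2$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:khinchin}]
For $f\in L^2$, the result follows from Theorem \ref{thm:deviation}(iii) and \eqref{eq:zorich}, because $\tau\leq\theta<(3+\theta)/4$.

To reach $L^p$, fix $b\in((3+\theta)/4,1)$ and put, for $g\in L^2$,
$$g^*(\lambda)=\sup_{n\geq1}n^{-b}\Big|\sum_{k=1}^ng(T^kx)-n\int g\Big|.$$
For $k\geq1$, the point $T_\lambda^kx$ is a piecewise affine function of $\lambda$ with derivative $a_k\neq0$ along $u$, so its distribution is absolutely continuous. Since $g^*$ is finite almost everywhere, Banach's principle shows that $g\mapsto g^*$ is continuous in measure. By Nikishin's theorem \cite[Chapter III.H]{Wo}, there are sets $E\subset\Delta$, of measure arbitrarily close to $1$, such that
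$$|\{\lambda\in E;\ g^*(\lambda)>t\}|\leq C_E\,t^{-2}\|g\|_2^2\qquad(g\in L^2,\ t>0).$$

Let $f\in L^p$, $\delta=(1-b)/3$ and $g_N=f\mathbf 1_{\{|f|\leq N^\delta\}}$. By the Borel--Cantelli lemma, almost surely $g_N^*\leq N^{2\delta}$ for all large $N$. On the other hand, $\|f-g_N\|_1=O(N^{-\delta(p-1)})$. Apply \eqref{eq:diagonal} to $|f-g_N|^{1/2}$ with $\eta<\delta(p-1)$. Almost surely, $\sum_{N\leq k<2N}|f-g_N|(T^kx)=o(N)$. Altogether $M_N(f-\int f)(T^Nx)=o(N)$, and summing over $N$ ends the proof.
\end{proof}

\section{Functions with large sums}

As in \cite{BBH}, the lower bound comes from random signs. We combine several consecutive sums in order to eliminate all the functions of $\Gamma_\lambda$ at once.

\begin{proof}[Proof of Theorem \ref{thm:sharp}]
Fix $(x,\lambda)$ and $n$. The $d+1$ linear forms $\chi\mapsto S_n\chi(T^{in}x)$, $0\leq i\leq d$, are linearly dependent on $\Gamma_\lambda$. So there are coefficients $r_i$ with $\max|r_i|=1$, depending only on the itinerary of length $(d+1)n$, such that
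$$\Lambda_nf=\sum_{i=0}^dr_iS_nf(T^{in}x)$$
vanishes on $\Gamma_\lambda$. For every $\chi\in\Gamma_\lambda$ we then have $|\Lambda_nf|\leq2(d+1)\max_{m\leq(d+1)n}|S_m(f-\chi)(x)|$. It is thus enough to obtain
\begin{equation}\label{eq:lower}
\limsup_n\frac{\log|\Lambda_nf|}{\log n}\geq\frac12-s\quad\text{for almost every }(x,\lambda).
\end{equation}

Let $\phi(y)=\max(0,1-|y|)$, let the $\epsilon_{j,l}$ be independent symmetric signs, and set
$$F(y)=\sum_{j\geq1}j^{-2}2^{-js}\sum_{0<l<2^j}\epsilon_{j,l}\,\phi(2^jy-l).$$
For every choice of signs, $F\in\mathcal C^s(\TT)$. Fix a continuous $f_0$, a number $t>0$, and $(x,\lambda)$ with $\lambda$ satisfying \eqref{eq:dioph} for all $\eta$. Let $j$ be large and $n=\lfloor2^{j(1-\eta)}\rfloor$. By Lemma \ref{lem:return}, the first $(d+1)n$ points of the orbit are more than $2^{1-j}$ apart. So the support of each $\phi(2^j\cdot-l)$ contains at most one of them. At all but two of these points, one of these functions is at least $1/2$. Hence at least $n-2$ of the signs $\epsilon_{j,l}$ occur in $\Lambda_nF$ with a coefficient of modulus at least $j^{-2}2^{-js-1}$. Conditioning on the other signs, the Littlewood--Offord inequality of Erd\H os \cite{Er} gives
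$$\mathbb P\big(|\Lambda_n(f_0+tF)|\leq n^{1/2-\eta}2^{-js}\big)\leq C_t\,j^2n^{-\eta}.$$
This is summable in $j$. By the Borel--Cantelli lemma and Fubini's theorem, and since $\eta$ is arbitrary, $f_0+tF$ almost surely satisfies \eqref{eq:lower}. Taking $f_0=0$ proves the first assertion.

Let now $s=0$. Let $\mathcal O_m$ be the set of continuous $f$ with zero mean such that
$$\big|\{(x,\lambda);\ |\Lambda_nf|>n^{1/2-1/m}\text{ for some }n\geq m\}\big|>1-1/m.$$
It is open by Fatou's lemma. It is dense by the above, since $\Lambda_n$ vanishes on constants. Every element of $\bigcap_m\mathcal O_m$ satisfies \eqref{eq:lower}.
\end{proof}

\section{Further remarks}

\subsection{Rotations with a prescribed point}
Question 6.1 of \cite{BBH} asks for the critical growth exponent of $\sum_{k<n}f(k\alpha)$, for $f$ continuous with zero mean and almost every $\alpha$. On the circle, Marstrand's example implies that it equals $1$.

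Indeed, let $\psi(n)=o(n)$ be positive. Consider the open set of such $f$ for which $\sum_{k<n}f(k\alpha)>m\psi(n)$ for some $n\geq m$, on a set of $\alpha$ of measure greater than $1-1/m$. Let $f_0$ be a trigonometric polynomial with zero mean, let $t>0$, and let $B$ be as in \eqref{eq:marstrand} with $|B|<1/2$. For almost every $\alpha$, the sums of $f_0+t(\mathbf 1_B-|B|)$ exceed $tn/3$ infinitely often. Approximating $\mathbf 1_B-|B|$ in measure by continuous functions with zero mean, bounded by $2$, shows that our open set is dense. So a generic $f$ has no rate $\psi$. By Theorem \ref{thm:khinchin}, the analogous exponent is less than $1$ for every irreducible permutation which is not a rotation.

\subsection{Open questions}
The exponent $(3+\tau)/4$ results from balancing Lemmas \ref{lem:low} and \ref{lem:high}. The proof of the latter uses no cancellation between different itineraries.

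\begin{question}
Can the error in Theorem \ref{thm:deviation}(iii) be replaced by $O(n^{1/2+\veps})$?
\end{question}

By Theorem \ref{thm:sharp} and Fubini's theorem, no smaller exponent is possible for $s=0$. Our truncation argument also leaves out the natural endpoint of the ergodic theorem.

\begin{question}
Does Theorem \ref{thm:khinchin} hold for $p=1$?
\end{question}

\end{document}
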